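\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-minimizing Identity Maps]{Manifolds with an Energy-minimizing Identity Map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Energy-minimizing maps, identity map, infima of energy functionals in homotopy classes}
\subjclass[2020]{Primary 53C43 Secondary 58E20}

\begin{abstract}
We prove that a closed manifold of dimension at least $11$ has a Riemannian metric whose identity map minimizes energy in its homotopy class if and only if it is not $2$-connected. This is the converse of a theorem of White. The identity is then the unique minimizer for an open set of metrics. We prove the corresponding result for the $p$-energy, for each $p \geq 2$, in all sufficiently large dimensions.
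\end{abstract}
\maketitle

\section{Introduction}

The identity map of a closed Riemannian manifold is always harmonic, but it is seldom known to have the least energy in its homotopy class. It does for metrics of nonpositive curvature \cite{ES,Har} and, more generally, for metrics without conjugate points \cite{CF}. It also does for K\"ahler metrics \cite{Li} and for the round metric on $\R P^n$ \cite{Cr}. Hoisington \cite{H23,H24} extended the results for complex and real projective spaces to arbitrary homotopy classes of their mappings, and Hattori \cite{Hat} treated related functionals on manifolds of special holonomy. Each of these arguments depends on special geometry. In the other direction there is a general obstruction, which is purely topological:

\begin{theorem}{\em (White \cite{Wh86})} \label{white}
Let $p \geq 1$, and let $(N,g)$ be a closed Riemannian manifold with $\pi_j(N)=0$ for $1 \leq j \leq p$. Then the identity map of $N$ is homotopic to maps of arbitrarily small $p$-energy.
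\end{theorem}

We show that in high dimensions there is no other obstruction:

\begin{theorem} \label{main}
For a closed manifold $N$ of dimension at least $11$, the following are equivalent:
\begin{enumerate}
\item $\pi_1(N) \neq 0$ or $\pi_2(N) \neq 0$.
\item For some Riemannian metric on $N$, the identity map minimizes energy in its homotopy class.
\item For a nonempty $C^2$-open set of Riemannian metrics on $N$, the identity map is the unique energy minimizer in its homotopy class.
\end{enumerate}
\end{theorem}

The domain and the target carry the same metric here. The problem is a global one. Every closed manifold of dimension at least $3$ has a metric of negative Ricci curvature \cite{Lo}, for which the identity is strictly stable \cite{Sm}; on a sphere, the infimum of the energy is nevertheless zero. The openness in (3) contrasts with the projective spaces, where arbitrarily small conformal changes of the canonical metrics can make the identity unstable, see \cite{Cr,H21}. \\

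Theorem \ref{main} follows from Theorem \ref{white} and the next result, in which $E_p$ is the $p$-energy:

\begin{theorem} \label{p_main}
Let $N$ be a closed $n$-manifold and $k$ the least positive integer with $\pi_k(N) \neq 0$. Suppose that $n \geq \max(11,2k+4)$, or that $n \geq 8$ and $b_1(N)>0$. Then there is a nonempty $C^2$-open set of metrics on $N$ such that, for every $p \geq \max(k,2)$, there is $c>0$ with
\begin{equation} \label{main_eqn}
E_p(F) \geq E_p(\Id) + c\int_N d(F(x),x)^2 \, dVol
\end{equation}
for all Lipschitz maps $F$ homotopic to the identity.
\end{theorem}

Thus the converse of Theorem \ref{white} holds for every $p \geq 2$ when $n \geq \max(11,2\lfloor p \rfloor+4)$. For example, Wei \cite{We} showed that for the canonical metric on $\mathbb H P^m$ the identity is unstable when $p<2+\frac{4m}{m+1}$, see also \cite{H21}. A different metric reaches the threshold allowed by Theorem \ref{white}:

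\begin{corollary}
For $m \geq 3$ there is a metric on $\mathbb H P^m$ whose identity map minimizes $p$-energy in its homotopy class exactly when $p \geq 4$.
\end{corollary}

The construction starts from a submanifold $X \subseteq N$ of codimension $3$ with trivial normal bundle, which cannot be contracted in $N$. We make $X$ very small and inflate its normal balls until they hold nearly all the volume. The parallel copies of $X$ receive different metrics, chosen so that mapping one copy to another is expensive. This holds most of $N$ in place. The rest of $N$ is attached through a neck along which a Hardy inequality holds, and this holds it in place too. The construction produces metrics on $N$ of the kind it requires on $X$, so it can be repeated. We use it once to pass from tori to manifolds with $b_1>0$, and once more to reach the general case.

\subsection*{Outline and Notation:} In Section \ref{prelims} we establish the pointwise inequalities used along the neck. In Section \ref{locked} we construct the metrics on tori and prove the extension from $X$ to $N$. In Section \ref{proofs} we prove Theorem \ref{p_main}. Closed manifolds are smooth and connected. We write $g_S$ for the round metric on $S^2$, $\mu$ for a volume measure normalized to have mass $1$, and $\|\cdot\|$ for the norm of $L^2(\mu)$. The norm of $dF$ for metrics $g$ on the domain and $g'$ on the target is $|dF|_{g,g'}$. The positive constants $c,C$ may change from line to line.

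\section{Preliminary Results} \label{prelims}

The $p$-energy of a map is $E_p(F)=\frac1p\int |dF|^p \, dVol$, and the energy is $E_2$. \\

We will also need Sobolev maps. A $W^{1,2}$ map from a ball to $\R/\Z$ lifts to a real $W^{1,2}$ function \cite{BZ}. Hence a $W^{1,2}$ map from a closed manifold to $\R/\Z$ is the sum of a smooth map and a real $W^{1,2}$ function, and every $f \in W^{1,2}(X,N)$ induces a homomorphism $f^*:H^1(N;\Z) \to H^1(X;\Z)$. It is computed by pulling back closed $1$-forms. It is therefore eventually constant along weakly convergent sequences, where it agrees with the homomorphism of the limit. By Fubini's theorem it commutes with restriction to almost every fibre of a product. \\

We will bound the energy from below by subtracting a divergence. This is a form of the method of calibrations, cf. \cite{Hat}. The use of the distance function on $N \times N$ follows the uniqueness theory of harmonic maps, as in \cite{JK}.

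\begin{definition}
Let $(N^n,g)$ be a Riemannian manifold and $\Omega \subseteq N$. A {\em displacement field} over $\Omega$ is a smooth family of vectors $V(x,z) \in T_xN$, for $x \in \Omega$ and $z \in N$, with $V(x,x)=0$ and $\partial_zV(x,x)=\Id$. Its {\em margin} is
\[ \M_V(x,z) = -n-2\dv_xV-|\partial_zV|^2. \]
\end{definition}

The model is $\log_xz=\exp_x^{-1}(z)$. Note that enlarging the metric at $z$ can only increase the margin.

\begin{lemma} \label{margin}
Let $V,V'$ be displacement fields and $\lambda:\Omega \to [0,1]$ a smooth function. For a $W^{1,2}$ map $F$, let $V_F(x)=V(x,F(x))$. Then:
\begin{gather}
|dF|^2-n-2\dv V_F = |dF-(\partial_zV)^*|^2+\M_V(x,F(x)), \label{square} \\
\M_{\lambda V+(1-\lambda)V'} \geq \lambda\M_V+(1-\lambda)\M_{V'}-2|d\lambda|\,|V-V'|. \label{glue}
\end{gather}
For every metric, $\M_V(x,\cdot)$ and its differential vanish at $x$.
\end{lemma}

\begin{proof}
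The chain rule gives (\ref{square}), and the convexity of $|\partial_zV|^2$ gives (\ref{glue}). In normal coordinates write $V=u+Q(u,u)+O(|u|^3)$, where $u=z-x$. When $x$ is the origin, $\dv_xV=-n-2\operatorname{tr}Q(\cdot,u)$ and $|\partial_zV|^2=n+4\operatorname{tr}Q(\cdot,u)$ up to $O(|u|^2)$. This proves the last statement.
\end{proof}

In the next lemma, $\dv Y-|Y|^2$ is the potential in the Hardy inequality associated with a vector field $Y$.

\begin{lemma} \label{hardy}
Let $Y$ be a vector field on $\Omega \subseteq (N^n,g)$, let $d=d(x,z)$, and let $\delta=\min(d,1)$.
\begin{enumerate}
\item If $N$ is a Hadamard manifold, $V=\log_xz-\frac12d^2Y$ has $\M_V \geq (\dv Y-|Y|^2)d^2$.
\item Let $N$ be closed and $0<\ell \leq \frac14$. Suppose that at each $x \in \Omega$ the injectivity radius exceeds $2\ell$, the sectional curvature on $B(x,2\ell)$ is at most $\ell^{-2}$, and $\dv Y-|Y|^2 \geq C_n\ell^{-2}$, for a suitable dimensional constant $C_n$. Then there is a displacement field $V$ over $\Omega$, independent of $z$ where $d \geq 2$, with
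\[ \M_V \geq \tfrac1{64}(\dv Y-|Y|^2)\delta^2, \qquad |V| \leq \delta+|Y|\delta^2, \]
and $|V-\log_xz| \leq |Y|\delta^2$ where $d \leq \ell/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=-\nabla_xd$. For $V=\eta(d)e-\psi(d)Y$, a direct calculation gives
\begin{equation} \label{radial}
\M_V=-(n-1)+2\eta\,\Delta_xd-\eta^2|\partial_ze|^2-|(1-\eta')e+\psi'Y|^2+2\psi\dv Y.
\end{equation}
On a Hadamard manifold, $\Delta_xd \geq (n-1)/d$ and $|\partial_ze|^2 \leq (n-1)/d^2$. This proves (1). \\

For (2), choose $\eta$ with $0 \leq \eta(t) \leq t$ and $|\eta'| \leq C$, equal to $t$ for $t \leq \ell/2$ and to $0$ for $t \geq \ell$. Smoothing $\delta$ gives a function $\widetilde\delta$, smooth off the diagonal, with $\frac12\delta \leq \widetilde\delta \leq 2\delta$ and $|\nabla\widetilde\delta| \leq 2$. We can take it equal to $d$ where $d \leq \ell$ and to $1$ where $d \geq 2$. Let $\psi=\widetilde\delta^2/16$ and $V=\eta(d)e-\psi Y$. Where $d \leq \ell$, (\ref{radial}) and Rauch's comparison theorem give
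\[ \M_V \geq \tfrac18\widetilde\delta^2\left(\dv Y-|Y|^2-\tfrac12C_n\ell^{-2}\right). \]
Where $d \geq \ell$ we have $\M_V \geq -n-1+2\psi\dv Y-(|\nabla_x\psi|^2+|\nabla_z\psi|^2)|Y|^2$, which implies the same bound. The remaining statements are immediate.
\end{proof}

We now construct the inflated normal ball. Fix a smooth function $b_0$, positive on $(0,30)$, with $b_0(r)=2r$ for $r \leq 20$ and $b_0(r)=30-r$ near $30$. Let $\Sigma_0$ be the manifold with metric $dr^2+b_0(r)^2g_S$, $0<r \leq 30$. It is an open $3$-ball {\em whose center is the point $r=30$}. The next lemma attaches a large copy of it to a given funnel. It is essential that the constant $C_*$ does not depend on the funnel.

\begin{lemma} \label{ball}
There is an absolute constant $C_*$ with the following property. Let $S>3$, and let $\beta:[0,S] \to [1,\infty)$ be smooth, with $\beta''>0$ and $\beta' \geq 4\beta$. For all large $R$ there is a closed $3$-ball $\Sigma$ with metric $g_\Sigma=dr^2+b(r)^2g_S$, $r_0 \leq r \leq 30R$, such that
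\[ b(r_0+s)=\beta(s) \ \text{ for } 0 \leq s \leq S, \qquad b(r)=Rb_0(r/R) \ \text{ for } r \geq r_*. \]
Here $r_0,r_*$ do not depend on $R$, and on $[r_0,r_*]$ the function $b$ is increasing and independent of $R$. There is also a displacement field $V(y,v)$ over $\{r \geq r_0+2\}$, independent of $v$ for $v$ near $\partial\Sigma$, with the following properties, where $d=d(y,v)$:
\begin{enumerate}
\item For some $c>0$, $\M_V \geq cd^2$ where $r(y) \leq R$.
\item $\M_V \geq -C_*\min(d/R,1)^2$ where $r(y) \geq R$.
\item Where $r(y) \leq r_0+S-1$, we have $\M_V \geq \min(d,1)^2$ and $\langle V,\partial_r\rangle \leq 1$. If in addition $d<1$, then $\langle V,\partial_r\rangle \leq \langle\log_yv,\partial_r\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1: a cone which slowly narrows.} Extend $\beta$ to a convex function which is eventually affine, with slope $\gamma_0>2$. Translating the variable, we obtain a convex function $b$ on an interval $[r_0,r_1]$, with $b(r_0+s)=\beta(s)$ and with $b(r)=\gamma_0r$ near $r_1$. For $r \geq r_1$ let $b(r)=\gamma(r)r$, where $\gamma=\gamma_0$ on $[0,2r_3]$, $\gamma=2$ on $[r_*,\infty)$, and $\varepsilon(r)=-r\gamma'/\gamma$ satisfies
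\[ 0 \leq \varepsilon \leq \varepsilon_0, \qquad |r\varepsilon'| \leq \varepsilon_0. \]
Here $\varepsilon_0$ is a small absolute constant, $r_3$ is chosen in Step 4, and $r_*$ is as large as necessary. Extend $b$ to a positive increasing function on $\R$, and let $M=\R \times S^2$ with metric $dr^2+b^2g_S$. The field $Y=\frac{b'}{2b}\partial_r$ satisfies
\begin{equation} \label{Y}
\dv Y-|Y|^2=\frac{b''}{2b}+\frac{b'^2}{4b^2}>0 \quad \text{for } r \geq r_0.
\end{equation}
We first construct a displacement field on $M$. \\

{\em Step 2: the convex part.} Since $\beta' \geq 4\beta$, there is a convex function $b_H$ on $[r_0+\frac14,\infty)$, equal to $r-r_0-\frac14$ near its left endpoint, with $b_H \leq b$ up to $r_0+1$, with $b_H=b$ on $[r_0+1,r_1]$, and with $b_H=\gamma_0r$ afterwards. The metric $dr^2+b_H^2g_S$ defines a Hadamard manifold $H$. Let $\varsigma$ be a close convex smoothing of $\max(r,r_0+\frac14)$. Define $\pi:M \to H$ by keeping the angular variable, and sending $r$ to $\varsigma(r)$ for $r \leq r_1$ and to $b(r)/\gamma_0$ for $r \geq r_1$. This map is smooth and $1$-Lipschitz, and it is an isometry on $\{r_0+1 \leq r \leq 2r_3\}$. For $r_0+2 \leq r(y) \leq r_3$ let
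\[ V_1(y,v)=\log_y\pi(v)-\tfrac12d_H^2Y, \qquad d_H=d_H(y,\pi(v)). \]
By Lemma \ref{hardy} and (\ref{Y}), $\M_{V_1} \geq |Y|^2d_H^2$. \\

{\em Step 3: the conical part.} Let $\varrho(v)$ equal $b_H(\varsigma(r(v)))/\gamma_0$ if $r(v) \leq r_1$, and $r(v)$ otherwise. Then $|d\varrho| \leq 1$ and $\gamma(\varrho)\varrho \leq b$. So in bounding a margin from below we may use the metric $d\varrho^2+\gamma(\varrho)^2\varrho^2g_S$ at $v$. Fix a smooth function $\alpha$ with $0 \leq \alpha' \leq 1$, equal to the identity on $[0,\frac{3\pi}4]$ and to $\pi$ on $[\frac{5\pi}4,\infty)$. \\

Let $r=r(y) \geq 2r_1$ and $\gamma=\gamma(r)$. Let $\theta$ be the distance in $S^2$ between the angular variables of $y$ and $v$, and let $e$ be the unit angular vector at $y$ which points toward $v$. Put
\[ t=\varrho/r, \qquad \Theta=\alpha(\gamma\theta), \qquad U=(t-1)^2+2t(1-\cos\Theta), \]
\[ V_2=V^r\partial_r+V^\theta e, \qquad V^r=r\left(t\cos\Theta-1-\tfrac14U\right), \qquad V^\theta=rt\sin\Theta. \]
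This is a smooth displacement field. Its margin is computed from
\begin{align*}
\dv_yV_2&=\partial_rV^r+\frac{2b'}bV^r-\frac1b\left(\partial_\theta V^\theta+V^\theta\cot\theta\right), \\
|\partial_vV_2|^2&=(\partial_\varrho V^r)^2+(\partial_\varrho V^\theta)^2+\frac{\gamma(r)^2}{\gamma(\varrho)^2}T, \qquad T=\alpha'^2\left(\tfrac94\sin^2\Theta+\cos^2\Theta\right)+\frac{\sin^2\Theta}{\gamma^2\sin^2\theta}.
\end{align*}
The result is $\M_{V_2} \geq \frac14U+2tI_1+I_2+I_3$, where
\begin{gather*}
I_1=(\alpha'-1)\cos\Theta+\left(\frac{\sin\Theta\cot\theta}\gamma-\cos\Theta\right), \qquad I_2=1+\tfrac94\sin^2\Theta+\cos^2\Theta-T, \\
I_3=\frac{2\varepsilon(r)}r\left(2V^r+\gamma\,\partial_\gamma V^r\right)-\left(\frac{\gamma(r)^2}{\gamma(\varrho)^2}-1\right)T.
\end{gather*}

Both $I_1$ and $I_2$ are nonnegative. If $\gamma\theta \leq \frac{3\pi}4$, this follows from $\gamma\cot\gamma\theta \leq \cot\theta$ and $\sin\gamma\theta \leq \gamma\sin\theta$. If $\frac{3\pi}4 \leq \gamma\theta \leq \frac{5\pi}4$, then $\theta \leq \frac{5\pi}8$, and it follows from $\cot\theta \geq -1$, $\gamma\sin\theta \geq 1$ and $-\cos\Theta \geq \sin\Theta$. In the remaining case $\Theta=\pi$. \\

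To bound $I_3$ we use the following estimates, whose constants are absolute:
\[ V^r/r=t-1+O(U), \quad \gamma\,\partial_\gamma V^r/r=O(U), \quad T=2+O(1-\cos\Theta), \quad 0 \leq T \leq 4. \]
If $\frac12 \leq t \leq 2$, then $\gamma(r)^2/\gamma(\varrho)^2-1=2\varepsilon(r)(t-1)+O(\varepsilon_0(t-1)^2)$, so the terms linear in $t-1$ cancel. For other $t$ we have $|t-1| \leq 2U$ and $\gamma(r)^2/\gamma(\varrho)^2-1 \leq 2\varepsilon_0|t-1|$. In both cases $I_3 \geq -C\varepsilon_0U$. Hence $\M_{V_2} \geq U/8$ for $\varepsilon_0$ small. \\

{\em Step 4: joining the two fields.} Let $r_2=4(r_1+|r_0|+1)$ and $r_2 \leq r=r(y) \leq r_3$. If $d(y,v) \leq r/4$, then $V_1=V_2$, by the usual formula for geodesics in a cone. Otherwise $d_H$ and $r\sqrt U$ both lie between $c(r+\varrho)$ and $C(r+\varrho)$, with constants depending only on $\gamma_0$. Then both margins are at least $c(1+t)^2$, and $|V_1-V_2| \leq Cr(1+t)^2$. If $r_3/r_2$ is large, there is a cutoff $\lambda$ on $[r_2,r_3]$ with $r|\lambda'|$ as small as we like. By (\ref{glue}) it joins $V_1$ and $V_2$ to a field $V_M$ over $\{r \geq r_0+2\}$, whose margin is at least a positive multiple of $d(y,v)^2$ on each compact set. The field $V_M$ does not depend on $v$ where $r(v) \leq r_0+\frac18$. \\

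{\em Step 5: closing the ball.} For large $R$, let $\Sigma$ agree with $M$ for $r_0 \leq r \leq 20R$ and with the rescaled $\Sigma_0$ for $r \geq r_*$. Fix smooth functions $\zeta,\tau$ on $\R$ with $\zeta'^2+\tau'^2 \leq 1$. We require that $\zeta(t)=t$ and $\tau(t)=0$ for $t \leq 3$, that $\tau(t)>0$ for $t>3$, and that $\tau$ is constant and $\zeta=-1$ for $t \geq 20$. For $r(y) \leq 2R$ and $v=(r',\omega) \in \Sigma$ let
\[ V(y,v)=V_M\big(y,(R\zeta(r'/R),\omega)\big)-\tfrac12R^2\tau(r'/R)^2\,Y(y). \]
This is independent of $v$ for $r' \geq 20R$. For $r' \leq 20R$, the map $v \mapsto ((R\zeta,\omega),R\tau)$ to $M \times \R$ is $1$-Lipschitz, because $b$ is increasing. Therefore
\[ \M_V \geq \M_{V_M}+R^2\tau^2(\dv Y-|Y|^2). \]
This gives (1). It also gives (3) for large $R$, since in that region $V_M=V_1$ and $|Y| \geq 2$. \\

Finally, fix a displacement field on $\Sigma_0$ over $\{r \geq 1\}$ which vanishes at distances greater than $\frac14$. Rescale it by $R$, and join $V$ to it on $R \leq r \leq 2R$ with a fixed rescaled cutoff. Both fields are bounded by $CR$, and near the diagonal they are rescalings of fixed displacement fields. Their difference is thus at most $CR\min(d/R,1)^2$, with $C$ absolute. Now (2) follows from Lemma \ref{margin}.
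\end{proof}

\section{Locked Families of Metrics} \label{locked}

Let $P$ be the closed unit ball in $\R^4$.

\begin{definition}
Let $X$ be a closed $m$-manifold, and let $\mathcal C \subseteq W^{1,2}(X,X)$ contain the smooth maps homotopic to the identity. A smooth family of metrics $(g_a)_{a \in P}$ on $X$, all with the same volume measure, is {\em $\Lambda$-locked on $\mathcal C$} if there is $c>0$ such that
\begin{equation} \label{lock}
\int_X|d\phi|^2_{g_a,g_{a'}}\,d\mu \geq m+\Lambda|a-a'|^2+c\int_Xd(\phi(x),x)^2\,d\mu
\end{equation}
for all $a,a' \in P$ and $\phi \in \mathcal C$. The distance is measured in any fixed metric.
\end{definition}

\begin{proposition} \label{torus}
Let $m \geq 5$ and $\Lambda>0$. There are a primitive class $\alpha \in H^1(T^m;\Z)$ and a family of metrics on $T^m=\R^m/\Z^m$ which is $\Lambda$-locked on the set of all $\phi$ for which $\phi^*\alpha$ is a nonzero multiple of $\alpha$.
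\end{proposition}

\begin{proof}
Identify $\R^4$ isometrically with a subspace of $\{\sum a_i=0\} \subseteq \R^m$. Let $\psi(t)=\cos2\pi t+\sin4\pi t$ and $k_i(x)=\psi(x_{i+1})-\psi(x_{i+2})$, with indices mod $m$. For $K^2=4m^2\Lambda$ and small $\epsilon \leq \frac14$, let
\[ g_a=\sum_{i=1}^me^{Ka_i+\epsilon k_i(x)}dx_i^2. \]
These metrics have the standard volume measure. Write $\phi(x)=Bx+v+u(x)$, where $B$ is an integer matrix, $v$ is constant and $u \in W^{1,2}(T^m,\R^m)$ has mean zero. The left side of (\ref{lock}) is at least $e^{-2K-2}|B|^2$. So (\ref{lock}) holds unless $B$ belongs to a finite set which does not depend on $\epsilon$. Choose $\alpha$ outside the eigenspaces of the transposes of the nonscalar matrices in this set. It remains to treat $B=j\,\Id$, for finitely many integers $j \neq 0$. \\

Let $z_i=K(a_i'-a_i)+\epsilon(k_i \circ \phi-k_i)$. Let $z_i^0$ be the same expression with $\phi$ replaced by $\phi_0(x)=jx+v$. Then
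\[ |d\phi|^2_{g_a,g_{a'}} \geq j^2\sum_ie^{z_i}+2j\sum_ie^{z_i}\partial_iu_i+e^{-2K-2}|Du|^2. \]
Since $z_i^0$ does not depend on $x_i$, the function $e^{z_i^0}\partial_iu_i$ has integral zero. Also $|z-z^0| \leq C\epsilon|u|$. By Poincar\'e's inequality, the integral of the middle term is at least $-C\epsilon\|Du\|^2$. Since $\sum z_i=0$, we have $\max z_i \geq |z|/m$, and so $\sum e^{z_i} \geq m+|z|^2/(2m^2)$. Finally, $k_i$ and $k_i \circ \phi_0$ have mean zero, so
\[ \|z\|^2 \geq \tfrac12K^2|a-a'|^2+\tfrac12\epsilon^2\|k \circ \phi_0-k\|^2-C\epsilon^2\|Du\|^2. \]
For small $\epsilon$, the left side of (\ref{lock}) is therefore at least
\[ j^2m+\Lambda|a-a'|^2+c\|k \circ \phi_0-k\|^2+c\|Du\|^2. \]
This proves (\ref{lock}) if $|j| \geq 2$. The function $\psi$ is not invariant under any reflection or nontrivial rotation of $\R/\Z$. Hence $\|k \circ \phi_0-k\|$ is at least $c$ if $j=-1$, and at least $c\,d(v,0)$ if $j=1$. This proves (\ref{lock}) in the remaining cases.
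\end{proof}

For the rest of this section, $(g_q)_{q \in P}$ is a family on $X^m$ which is $\Lambda$-locked on $\mathcal C$, and $N$ is a closed manifold of dimension $n=m+3$ which contains $X \times \Sigma_0$ as an open subset. We will construct a similar family on $N$. \\

We first assign a metric to each fibre $X \times \{y\}$. Fix a diffeomorphism $\iota$ from $\Sigma_0$ to the open unit ball of $\R^3$, and let $\nu=(1,\iota):\Sigma_0 \to \R^4$. Fix a cutoff $\chi(r)$ equal to $0$ for $r \leq \frac12$ and to $1$ for $r \geq 1$. For $a \in P$ let
\[ h(y,a)=\tfrac13\chi(r(y))\left(1+\tfrac14\langle a,\nu(y)\rangle\right)\nu(y). \]
Then $|h| \leq \frac23$. We also regard $h(\cdot,a)$ as a function on $N$, zero outside $X \times \Sigma_0$. Where $r \geq 1$, the first coordinate of $h$ is at least $\frac15$, and dividing by it recovers $\nu$. It follows that there is an absolute constant $c_*>0$ such that, for $r(y) \geq 1$ and all $v \in \Sigma_0$,
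\begin{equation} \label{key}
|h(v,a')-h(y,a)|^2 \geq c_*\left(\min(d_{\Sigma_0}(y,v),1)^2+\langle a-a',\nu(y)\rangle^2\right).
\end{equation}

Next we make the fibres small compared with the rest of $N$. Let $D=\{r \geq \frac14\} \subseteq \Sigma_0$, with a metric $g_D$ equal to $dr^2+g_S$ for $r \leq \frac12$. Let $\Phi_1$ be a smooth map from $N$ to a Euclidean space which, on $X \times D$, is the projection to $D$ followed by an isometric embedding. Let $\Phi_2$ be an embedding of $N$, and let $\upsilon \geq 0$ be a smooth function with zero set $X \times D$. The map $\Phi=(\Phi_1,\upsilon,\upsilon\Phi_2)$ is an immersion outside $X \times D$. Its level sets are the fibres $X \times \{y\}$, $y \in D$, and the points outside $X \times D$. For $L \geq 1$ define metrics on $N$ by
\[ \widehat g_{L,a}=\chi(8r)\,g_{h(y,a)}+L^2|d\Phi|^2, \]
where the first term is pulled back from $X$ and extended by zero. \\

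Fix $p \geq 2$. Let $\Gamma=0$ if $p=2$, and let $\Gamma(t)=\epsilon_p\max(t-4\sqrt n,0)^p$ if $p>2$. By convexity we can choose $\epsilon_p>0$ so that
\begin{equation} \label{gamma}
t^p-n^{p/2} \geq \tfrac p2\,n^{p/2-1}\left(t^2-n+2\Gamma(2t)\right) \quad \text{for all } t \geq 0.
\end{equation}
Finally, let $\mathcal A \subseteq W^{1,2}(X,N)$ be a set of maps with the following property, which will come from the topology of $N$:

\begin{itemize}
\item[(T)] If $f_i \in \mathcal A$ converges weakly in $W^{1,p}$ to $f$, and $d(\Phi \circ f_i) \to 0$ in $L^p$, then $f=(\phi,y)$ for some $\phi \in \mathcal C$ and some point $y \in D$.
\end{itemize}

For $x \in X$ and $z \in N$, let $\rho(x,z)=d_{g_0}(x,x')$ if $z=(x',y') \in X \times \Sigma_0$, and let $\rho(x,z)=1$ otherwise.

\begin{lemma} \label{fibre}
There are $L \geq 1$ and $c_1>0$ such that, for all $y \in D$, $a,a' \in P$ and $f \in \mathcal A$,
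\begin{equation} \label{fibre_eqn}
\int_X\left(|df|^2+\Gamma(|df|)\right)d\mu \geq m+\int_X\left(\tfrac\Lambda2|h(f,a')-h(y,a)|^2+c_1\rho(x,f(x))^2\right)d\mu,
\end{equation}
where $|df|$ is taken with respect to $g_{h(y,a)}$ and $\widehat g_{L,a'}$.
\end{lemma}

\begin{proof}
Give $X \times P$ the metric $g_q+|dq|^2$. By Nash's theorem it has an isometric embedding $J$ in a round sphere centered at the origin of a Euclidean space. Let $J_q=J(\cdot,q)$. If $w$ is a vector-valued function on $(X,g_q)$ and $u=w-J_q$, then
\begin{equation} \label{expand}
\|dw\|^2-m=\int_X\left(|du|^2-2\Delta J_q \cdot u\right)d\mu.
\end{equation}
The slices $X \times \{q\}$ are minimal, since their volume measures agree. So $\Delta J_q$ is normal to $J(X \times P)$. Hence there are quadratic forms $B_{q,x}$, continuous in $(q,x)$, with
\begin{equation} \label{taylor}
-2\Delta J_q \cdot u=B_{q,x}(u)+O(|u|^3) \quad \text{wherever } w(x) \in J(X \times P).
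\end{equation}
Let $Q_q(u)=\int(|du|^2+B_{q,x}(u))\,d\mu$. Let $|q|<1$, let $\xi$ be a vector field on $X$, and let $\dot q \in \R^4$. Apply (\ref{lock}) to $\phi=\exp(t\xi)$ with parameters $q$ and $q+t\dot q$, and let $t \to 0$. This gives
\begin{equation} \label{second}
Q_q(dJ(\xi,\dot q)) \geq \Lambda|\dot q|^2+c\|\xi\|^2,
\end{equation}
first for smooth $\xi$ and then, by density, for $\xi \in W^{1,2}$. \\

Suppose the lemma is false. Then (\ref{fibre_eqn}) fails for a sequence $f_i,y_i,a_i,a_i'$ with $L_i \to \infty$ and $c_1=1/i$. We pass to subsequences freely. Let $q_i=h(y_i,a_i) \to q$, $H_i=h(f_i,a_i')$ and $t_i=\|d(\Phi \circ f_i)\|$. The right side of (\ref{fibre_eqn}) is bounded, and $t^p \leq C(1+t^2+\Gamma(t))$. So (T) applies: $f_i$ converges weakly to some $(\phi,y_\infty)$ with $\phi \in \mathcal C$, and $H_i$ converges in $L^2$ to a constant $q'$. \\

Let $\psi$ be a cutoff on $N$, equal to $1$ near $X \times D$ and supported in $X \times \{r>\frac18\}$. Put $w_i=\psi(f_i)\,J(\mathrm{pr}_Xf_i,H_i)$. Both $|d\psi|$ and $|dh|$ are bounded by $C|d\Phi|$, and $|J|$ is constant. For large $i$ we therefore have
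\begin{equation} \label{w}
|dw_i|^2+\tfrac12L_i^2|d(\Phi \circ f_i)|^2 \leq |df_i|^2.
\end{equation}
By lower semicontinuity, $\int|d\phi|^2_{g_q,g_{q'}}d\mu \leq m+\frac\Lambda2|q-q'|^2$. By (\ref{lock}), $\phi=\Id$ and $q'=q$. \\

Let $u_i=w_i-J_{q_i}$ and $e_i=\|u_i\| \to 0$. Let $Z_i$ be the set where $\psi(f_i) \neq 1$. On $Z_i$, the map $\Phi \circ f_i$ stays a definite distance from its mean, so Poincar\'e's inequality gives $\mu(Z_i) \leq Ct_i^2$. Outside $Z_i$, (\ref{taylor}) applies and $|H_i-q_i|+\rho(x,f_i) \leq C|u_i|$. From (\ref{expand}), (\ref{w}) and the failure of (\ref{fibre_eqn}) we get
\[ \|du_i\|^2+\tfrac12L_i^2t_i^2<C(e_i^2+t_i^2). \]
Thus $e_i>0$ and $t_i=o(e_i)$. Moreover $u_i/e_i$ converges, weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere, to some $u$ with $\|u\|=1$. This limit is tangent to $J(X \times P)$, so $u=dJ(\xi,\dot q)$. Here $\dot q$ is the $L^2$ limit of $(H_i-q_i)/e_i$, and it is constant because $\|dH_i\| \leq Ct_i$. Both $\mu(Z_i)$ and $\int|u_i|^3d\mu$ are $o(e_i^2)$. Subtracting $m$ from the failed inequality and dividing by $e_i^2$, we find in the limit that $Q_q(u) \leq \frac\Lambda2|\dot q|^2$. By (\ref{second}), $u=0$, a contradiction.
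\end{proof}

The next proposition is the main step of the construction.

\begin{proposition} \label{extension}
There is an absolute constant $\kappa>0$ such that, if $\Lambda \geq 1/\kappa$ and {\em (T)} holds, then $N$ has a smooth family of metrics $(G_a)_{a \in P}$ with a common volume measure and the following property. For some $c>0$ and all $a,a' \in P$,
\begin{equation} \label{extension_eqn}
\int_N\left(|dF|^2+\Gamma(|dF|)\right)d\mu \geq n+\kappa\Lambda|a-a'|^2+c\int_Nd(F(x),x)^2\,d\mu
\end{equation}
for every $F \in W^{1,2}(N,N)$ with $F(\cdot,y) \in \mathcal A$ for almost all $y \in D$. Here $|dF|=|dF|_{G_a,G_{a'}}$.
\end{proposition}

\begin{proof}
Fix $L$ and $c_1$ as in Lemma \ref{fibre}, and write $\widehat g_a=\widehat g_{L,a}$. These metrics agree on the closure $N_0$ of $N \setminus (X \times D)$. Fix a metric $g_-$ on $N$ with $g_- \leq \widehat g_a$ for all $a$, with equality on $N_0$. Fix $\ell_0 \leq \frac14$ for which $g_-$ satisfies the curvature and injectivity radius hypotheses of Lemma \ref{hardy}(2) everywhere. We will choose a domain $W$ and large numbers $K,K',A,S,R$, in this order. \\

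{\em Step 1: a thin core.} The cut locus of $\partial N_0$ in $N_0$ has measure zero. Follow the normal geodesics from $\partial N_0$ for a smooth time slightly less than the cut time. This removes a collar from $N_0$, and leaves a smooth connected compact domain $W$ whose volume is as small as we like. By the Sobolev inequality, its first Dirichlet eigenvalue $\lambda_1$ is then as large as we like. Fix $W$ with $\lambda_1 \geq 2C_n\ell_0^{-2}$. \\

Let $w>0$ be the first eigenfunction and $Y_0=-\frac12\nabla\log w$. Then $\dv Y_0-|Y_0|^2=\frac12\lambda_1+|Y_0|^2$. Let $V_0$ be the field over the interior of $W$ given by Lemma \ref{hardy}(2) for $g_-$ and $Y_0$. Write $t=d(x,\partial W)$ and $\delta_-=\min(d_{g_-},1)$. By Hopf's boundary lemma,
\begin{equation} \label{core}
\M_{V_0} \geq c\,\delta_-^2/t^2, \qquad |Y_0| \leq C/t.
\end{equation}

{\em Step 2: the metrics.} On a neighborhood of the collar choose a function $s$ without critical points, with $s=0$ on $\partial W$ and $s=s_1>0$ on $\partial N_0$. We take $s=s_1+L(r-\frac14)$ on $X \times \{\frac14 \leq r \leq \frac12\}$. The gradient lines of $s$ identify its level sets with $X \times S^2$. In these coordinates $\widehat g_a=u^2ds^2+\widehat g^{(s)}$, where $u>0$ and the $\widehat g^{(s)}$ are metrics on $X \times S^2$. For $s \geq s_1$ this is $g_0+ds^2+L^2g_S$, and we extend it by this formula to all $s \geq s_1$. Fix a smooth convex function $\varphi$ with $\varphi(\sigma)=0$ for $\sigma \leq 0$ and $\varphi(\sigma)=e^\sigma$ for $\sigma \geq 2$. Let
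\[ g^A=u^2ds^2+\widehat g^{(s)}+\varphi(As)^2g_S. \]

For large $A$, Lemma \ref{ball} applies to $\beta(\sigma)=(L^2+e^{2A(s_1+\sigma)})^{1/2}$. Let $\Sigma$ and $V$ be the resulting ball and field. From now on $r$ is the radial coordinate of $\Sigma$, and $s=s_1+r-r_0$ on $X \times \Sigma$. Identify $\Sigma$ with $D$ by a radial diffeomorphism which is $r \mapsto \frac14+(r-r_0)/L$ near $r_0$, is $r \mapsto r/R$ for $r \geq R/2$, and has derivative at most $1/L$. For large $R$ we then have $g_\Sigma \geq L^2g_D$. Define
\[ G_a=g_- \ \text{ on } W, \qquad G_a=g^A \ \text{ on } N_0 \setminus W, \qquad G_a=g_{h(y,a)}+g_\Sigma \ \text{ on } X \times \Sigma. \]
These metrics are smooth and have the same volume measure, and $G_a \geq \widehat g_a \geq g_-$. They do not depend on $a$ outside $X \times \{r \geq R/2\}$, and they equal $g^A$ up to $s=s_1+S$. Let $\delta=\min(d_{G_0},1)$. \\

{\em Step 3: the funnel.} Suppose that $A_i \to \infty$ and that $A_is(x_i)$ is bounded below. We claim that a subsequence of the pointed metrics $(A_i^2g^{A_i},x_i)$ converges smoothly to a Hadamard manifold. Let $\omega_1,\omega_2$ be the eigenvalues, relative to $g_S$, of the quotient metric induced by $\widehat g^{(s)}$ on $TS^2$. If $A_is(x_i)$ is bounded, rescale local coordinates by $A_i$. After a linear change of coordinates, the limit is the product of $\R^m$ with
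\[ u^2d\sigma^2+(\omega_1+\varphi(\sigma)^2)\,d\theta_1^2+(\omega_2+\varphi(\sigma)^2)\,d\theta_2^2 \quad \text{on } \R^3, \]
where $u$ and $\omega_j$ are now constants. This has nonpositive curvature, because the functions $(\omega_j+\varphi^2)^{1/2}$ are convex and nondecreasing. If $A_is(x_i) \to \infty$, rescale the coordinates of $S^2$ by the additional factor $e^{A_is(x_i)}$. The limit is the product of $\R^m$ with a hyperbolic $3$-space. This proves the claim. Consequently, given $K$ and $K'$, for large $A$ the curvature and injectivity radius hypotheses of Lemma \ref{hardy}(2) hold with $\ell=K'/A$ on
\[ \Omega=\{-K/A \leq s \leq s_1+S-1\}. \]

For the metric $g^A$ we have, uniformly in $A$,
\[ \Delta s=\frac A{u^2}\sum_{j=1}^2\frac{\varphi\varphi'}{\omega_j+\varphi^2}(As)+O(1). \]
The sum is nonnegative, and it is at least $1$ where $As \geq \sigma_1$, for a fixed $\sigma_1 \geq 2$. Choose a smooth nondecreasing function $\vartheta \leq \frac12$ with $\vartheta(\sigma)=\frac12(\sigma_1+2-\sigma)^{-1}$ for $\sigma \leq \sigma_1$. Let $Y_1=A\vartheta(As)\nabla s$. Since $\vartheta'=2\vartheta^2$ for $\sigma \leq \sigma_1$, we get
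\[ \dv Y_1-|Y_1|^2 \geq |Y_1|^2-C|Y_1|. \]
On $\Omega$ we have $cA/K \leq |Y_1| \leq CA$. So if $K'/K$ is large, and then $A$ is large, Lemma \ref{hardy}(2) for $G_0$ gives a field $V_1$ over $\Omega$ with
\begin{equation} \label{funnel}
\M_{V_1} \geq \tfrac1{128}|Y_1|^2\delta^2.
\end{equation}
The bounds (\ref{core}) and (\ref{funnel}) hold with any $G_a$ on the domain and any $G_{a'}$ on the target. For $V_0$ this is because $G_{a'} \geq g_-$. For $V_1$ it is because $\partial_zV_1=0$ wherever $G_{a'} \neq G_0$. \\

{\em Step 4: joining the core to the funnel.} Consider $x$ with $-K/A \leq s(x) \leq -1/A$. The constants in this paragraph do not depend on $K,K',A,S,R$. The quantities $t$, $|s|$ and $1/|Y_1|$ are comparable at $x$. Also $\delta_- \leq \delta \leq C\delta_-$ at $(x,z)$. Indeed, if $\delta_-$ is small, we can join $z$ to $x$ by a segment of an $s$-line and a path in $W$, with total $g_-$-length at most $C\delta_-$, and such paths have the same length for $G_0$. Thus both margins are at least $c\delta^2/t^2$. If $\delta_- \leq ct$, the two metrics have the same $\log_xz$, and both fields are within $C\delta^2/t$ of it. Otherwise both fields are bounded by $C\delta^2/t$. In either case $|V_0-V_1| \leq C\delta^2/t$. For large $K$ there is a cutoff $\lambda$ on $[-K/A,-1/A]$ with $|s\lambda'(s)|$ as small as we like. \\

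Fix $K$ so that (\ref{glue}) preserves half of this lower bound for the margins, and then fix $K'$ and $A$. We obtain a field $V'$ over $W \cup \Omega$ with $\M_{V'} \geq c\delta^2$, equal to $V_1$ where $s \geq 0$. The constant does not depend on $S$ or $R$. \\

{\em Step 5: the inequality.} Let $v:X \times \Sigma \to \Sigma$ be the projection. For other points $z \in N$, let $v(z)$ be any point of $\partial\Sigma$. Then $V(y,v(z))$ is smooth in $z$, and we regard it as a field on $X \times \Sigma$ tangent to the second factor. On $X \times \Sigma$ the volume measure is a product and $|dF|^2=|d_XF|^2+|d_\Sigma F|^2$. As in (\ref{square}),
\[ |d_\Sigma F|^2-3-2\dv V_F \geq \M_V(y,v(F)). \]
Let $\lambda$ be a nonincreasing function of $s$, equal to $1$ on $W$ and for $s \leq s_1+2$, equal to $0$ for $s \geq s_1+S-1$, and with $|\lambda'| \leq 2/(S-3)$. The divergence of $\lambda V'_F+(1-\lambda)V_F$ has integral zero. Applying Lemma \ref{fibre} on almost every fibre, we obtain
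\begin{equation} \label{total}
\int_N\left(|dF|^2+\Gamma(|dF|)-n\right)d\mu \geq \int_N\left(\lambda\M_{V'}+(1-\lambda)\mathcal E+2|\lambda'|\langle V'-V,\partial_s\rangle\right)d\mu,
\end{equation}
where
\[ \mathcal E=\M_V(y,v(F))+\tfrac\Lambda2|h(F,a')-h(y,a)|^2+c_1\rho(x,F)^2. \]

On the support of $\lambda'$, Lemma \ref{ball}(3) gives $\mathcal E \geq c\delta^2$. Together with the bounds in Lemma \ref{hardy}(2), it also gives $\langle V'-V,\partial_s\rangle \geq -C\delta^2$ there. These constants do not depend on $S$ or $R$. Fix $S$ so large that the integrand on the right of (\ref{total}) is at least $c\delta^2$ on this set. By Lemma \ref{ball}(1), it is then at least a positive multiple of $\delta^2$ everywhere outside $X \times \{r \geq R\}$. \\

On $X \times \{r \geq R\}$, (\ref{key}) and Lemma \ref{ball}(2) give
\[ \mathcal E \geq \left(\tfrac18c_*\Lambda-C_*\right)\min\big(d_\Sigma(y,v(F))/R,1\big)^2+c_1\rho^2+\tfrac12c_*\Lambda\langle a-a',\nu(y)\rangle^2. \]
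If $c_*\Lambda>8C_*$, the first two terms are at least a positive multiple of $\delta^2$. As $R \to \infty$, the measure $\mu(X \times \{r \geq R\})$ tends to a positive absolute constant. The components of $\nu$ are linearly independent on $\{r \geq 1\} \subseteq \Sigma_0$. So for large $R$ the integral of the last term is at least $\kappa\Lambda|a-a'|^2$, with $\kappa$ absolute. Since $N$ is compact, this proves (\ref{extension_eqn}).
\end{proof}

\section{Metrics with an Energy-minimizing Identity Map} \label{proofs}

We now apply Proposition \ref{extension} twice. In both cases the task is to verify (T). Note that a limit $f$ as in (T) has $\Phi \circ f$ constant. So it is either constant or of the form $(\phi,y)$, with $y \in D$ and $\phi \in W^{1,p}(X,X)$.

\begin{proposition} \label{betti}
Let $N$ be a closed manifold of dimension $n \geq 8$ with $b_1(N)>0$. For every $\Lambda>0$, $N$ has a family of metrics which is $\Lambda$-locked on the set of $W^{1,2}$ maps inducing an isomorphism of $H^1(N;\R)$.
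\end{proposition}

\begin{proof}
Let $m=n-3$ and $p=2$. Proposition \ref{torus}, with constant $\max(\Lambda,1)/\kappa$, gives a class $\alpha$ and a locked family on $X=T^m$. Write $T^m=S^1 \times T^{m-1}$ so that the first projection represents $\alpha$. Choose an embedded loop in $N$ which preserves orientation and is nonzero in $H_1(N;\R)$. It has a neighborhood $S^1 \times \R^{m+2}$. This contains $T^m \times \Sigma_0$ as an open subset, because $T^{m-1}$ embeds in $\R^m$ as a hypersurface. The image of $H^1(N;\R)$ in $H^1(T^m;\R)$ is $\R\alpha$. \\

Let $\mathcal A$ consist of the maps $f \in W^{1,2}(T^m,N)$ with $f^*H^1(N;\R)=\R\alpha$. This set is closed under weak limits. A limit as in (T) is therefore nonconstant, and equals $(\phi,y)$ with $\phi^*\alpha$ a nonzero multiple of $\alpha$. So (T) holds. If $F$ induces an isomorphism of $H^1(N;\R)$, then $F(\cdot,y) \in \mathcal A$ for almost every $y$. The result follows from Proposition \ref{extension}.
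\end{proof}

The proof of the next proposition uses restriction to generic submanifolds, as in \cite{Wh88}. It also uses extension by averaging to a hyperbolic half-space, as in \cite{BBM,VS}.

\begin{proposition} \label{general}
Let $N$ and $k$ be as in Theorem \ref{p_main}, with $n \geq \max(11,2k+4)$, and let $p=\max(k,2)$. There are a metric $G$ on $N$ and $c>0$ such that
\begin{equation} \label{general_eqn}
\int_N\left(|dF|^2-n+\Gamma(|dF|)\right)dVol_G \geq c\int_Nd(F(x),x)^2\,dVol_G
\end{equation}
for all Lipschitz maps $F$ homotopic to the identity.
\end{proposition}

\begin{proof}
Compose a map $T^k \to S^k$ of degree one with an essential map $S^k \to N$, and perturb the result to an embedding. If $k=1$, this is a noncontractible loop. If $k \geq 2$, it is nonzero in $H_k(N;\Z)$ by the Hurewicz theorem. Its normal bundle has rank $n-k \geq k+4$, so it splits as $E \oplus \R^2$, where $E$ has a nowhere vanishing section. Let $\varpi:X \to T^k$ be the sphere bundle of $E$, with a section $\sigma$. Then $X$ lies in $N$ with trivial normal bundle of rank $3$, which gives $X \times \Sigma_0 \subseteq N$. \\

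The fibres of $\varpi$ are spheres of dimension at least $k+1$. So $\varpi$ induces isomorphisms of homotopy and homology groups in degrees at most $k$. In particular $b_1(X)=k$, and $\pi_k(X)=0$ if $k \geq 2$. Since $\dim X \geq 8$, Proposition \ref{betti} gives a family on $X$ which is $(1/\kappa)$-locked on the set $\mathcal C$ of maps inducing an isomorphism of $H^1(X;\R)$. Let $\mathcal A$ be the set of Lipschitz maps $X \to N$ homotopic to the inclusion. By Proposition \ref{extension} with $a=a'=0$, it suffices to prove (T). \\

Let $f_i$ and $f$ be as in (T). If $f=(\phi,y)$, then $\varpi \circ \phi=B\varpi+u$, where $u \in W^{1,p}(X,\R^k)$ and $B$ is the integer matrix which describes $\phi^*$. We must show that $f$ has this form and that $\det B \neq 0$. Move $\sigma$ by the flows of finitely many vector fields which span $TX$. By Fubini's theorem and Fatou's lemma, almost every small perturbation $\sigma'$ has the following properties along a subsequence. The maps $v_i=f_i \circ \sigma'$ converge weakly in $W^{1,p}(T^k,N)$ to $v=f \circ \sigma'$, and $d(\Phi \circ v_i) \to 0$ in $L^p$. Moreover, if $f=(\phi,y)$, the decomposition of $\varpi \circ \phi$ holds along $\sigma'$, with $u \circ \sigma' \in W^{1,p}$. Each $v_i$ is homotopic to the embedded torus. \\

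If $k=1$, the loops $v_i$ converge uniformly, so $v$ is noncontractible in $N$. Hence $f$ is not constant and $B \neq 0$. \\

Now let $k \geq 2$, so that $p=k$. Embed $N$ in a Euclidean space, with nearest-point projection $\Pi$. Give $T^k \times (0,\infty)$ the hyperbolic metric $(|dx|^2+dt^2)/t^2$. Let $\overline v_i(x,t)$ be the mean of $v_i$ over $B(x,t)$, and let $o_i(x,t)$ be the mean of $|v_i-\overline v_i(x,t)|$ over that ball. Then $d(\overline v_i,N) \leq o_i$. By compactness there is $\eta>0$ such that each subset of $N$ on which $\Phi$ has oscillation less than $\eta$ lies in $X \times \Sigma_0$ or in a ball. Both of these have $\pi_k=0$. Fix $\epsilon>0$, small compared with $\eta$ and with the width of a tubular neighborhood of $N$. \\

By Poincar\'e's inequality, $o_i(x,t)$ is at most $Ct$ times the maximal function of $|dv_i|$ at $x$. Integrating $t^{-k-1}$ in $t$ and using the maximal inequality, we find that $\{o_i \geq \epsilon/2\}$ has hyperbolic volume at most $C\epsilon^{-k}\int|dv_i|^k$. The functions $o_i$ are uniformly Lipschitz in the hyperbolic metric. Hence $\{o_i \geq \epsilon,\ t \leq 1\}$ is covered by a bounded number of unit balls. Pass to a subsequence along which the heights of their centers, and the distances between their centers, converge in $[0,\infty]$. Merge the balls which stay a bounded distance apart. Then, for each small $t_1$ and all large $i$, the set $\{o_i \geq \epsilon,\ t \leq t_1\}$ lies in the interior of finitely many disjoint embedded closed balls in $\{t<t_1\}$, whose radii are bounded independently of $i$. \\

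On the boundary of such a ball, $\Phi \circ \Pi\overline v_i$ is within $C\epsilon$ of the mean of $\Phi \circ v_i$ over $B(x,t)$. The hyperbolic gradient of this mean is at most $C\|d(\Phi \circ v_i)\|_{L^k}$, which tends to zero. By the choice of $\eta$, the map $\Pi\overline v_i$ is null-homotopic on each of these boundary spheres. It is continuous on the rest of $T^k \times [0,t_1]$, and it equals $v_i$ at $t=0$. Therefore $\Pi\overline v_i(\cdot,t_1)$ is homologous to $v_i$. Letting $i \to \infty$, we conclude that $\Pi\overline v(\cdot,t_1)$ is nonzero in $H_k(N;\Z)$ for all small $t_1$. \\

In particular $f$ is not constant, so $f=(\phi,y)$. The mean oscillations of the $W^{1,k}$ maps $v$ and $u \circ \sigma'$ over balls of radius $t_1$ tend uniformly to zero with $t_1$. So for small $t_1$ the map $\Pi\overline v(\cdot,t_1)$ takes values in $X \times \Sigma_0$. Its projection to $T^k$ is uniformly close to the sum of $B\varpi \circ \sigma'$ and a continuous $\R^k$-valued function, and hence has degree $\det B$. Since $\varpi$ is injective on $H_k$, this degree is not zero.
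\end{proof}

\begin{proof}[Proof of Theorem \ref{p_main}]
First let $p=\max(k,2)$. There is a metric $G$ satisfying (\ref{general_eqn}), by Proposition \ref{general}, or by Proposition \ref{betti} if $b_1(N)>0$. We show that (\ref{main_eqn}) holds for all metrics $g$ near $G$. Let
\[ I_g(F)=\int_N\left(|dF|^2_{g,g}-n\right)dVol_g, \qquad \mathcal D(F)=\int_Nd_G(F(x),x)^2\,dVol_G. \]
Fix any displacement field $V$ over $N$; this notion does not involve a metric. By (\ref{square}), $I_g(F)$ is the integral of $|dF-(\partial_zV)^*|^2+\M_V$, computed in $g$. For every metric, $(\partial_zV)^*$ is the identity on the diagonal, and $\M_V$ vanishes there together with its differential, by Lemma \ref{margin}. Given $\epsilon>0$, if $g$ is close enough to $G$ in $C^2$, these two quantities therefore change by at most $\epsilon d$ and $\epsilon d^2$ respectively. Since $|\M_V| \leq Cd^2$, it follows that
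\[ I_g(F) \geq (1-C\epsilon)I_G(F)-C\epsilon\,\mathcal D(F). \]
We also have $\Gamma(|dF|_{G,G})\,dVol_G \leq 2\Gamma(2|dF|_{g,g})\,dVol_g$. For small $\epsilon$, (\ref{general_eqn}) now gives
\[ I_g(F)+2\int_N\Gamma(2|dF|_{g,g})\,dVol_g \geq \tfrac c2\,\mathcal D(F). \]
By (\ref{gamma}), this implies (\ref{main_eqn}). For an exponent $p'>p$, the result follows from the inequality $t^{p'}-n^{p'/2} \geq \frac{p'}p\,n^{(p'-p)/2}(t^p-n^{p/2})$.
\end{proof}

The dimension $11$ arises from the method: the torus in Proposition \ref{torus} has dimension at least $5$, and each use of Proposition \ref{extension} adds $3$. We do not know whether Theorem \ref{main} holds in dimensions $3$ through $10$. Our argument also leaves open the converse of Theorem \ref{white} for $1 \leq p<2$, for $\mathbb H P^2$ with $p=4$, and for the Cayley plane with $p=8$.

\end{document}
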